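\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\oPsi}{\overline{\Psi}}

\begin{document}

\title{The adiabatic limit for Yang--Mills instantons and monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study slowly moving Yang--Mills instantons in $4+1$ dimensions and BPS monopoles in $3+1$ dimensions, for ill-prepared perturbations that are small only in the energy norm. For instantons of any charge and any compact gauge group, we prove Manton's geodesic approximation for all such perturbations, and we show that no singularity forms before the geodesic ends. For $SU(2)$ monopoles, we bound the deviation from geodesic motion by the energy initially stored in bound states, so that radiation has no effect on the limit.
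\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact group of unitary matrices, whose Lie algebra $\mathfrak g$ carries an invariant scalar product, and let $d=3$ or $d=4$. We are concerned with the system
\begin{equation}\label{ym}
\partial_t^2\psi_\nu=\nabla_\mu F_{\mu\nu},\qquad \nabla_\mu\partial_t\psi_\mu=0
\end{equation}
for a field $\psi=(\psi_1,\dots,\psi_4):\R\times\R^d\to\mathfrak g^4$, where
\[
\nabla_\mu=\nabla^\psi_\mu=\partial_\mu+[\psi_\mu,\cdot\,],\qquad
F_{\mu\nu}=F_{\mu\nu}(\psi)=\partial_\mu\psi_\nu-\partial_\nu\psi_\mu+[\psi_\mu,\psi_\nu].
\]
Greek indices run from $1$ to $4$, repeated indices are summed, and $\partial_4=0$ if $d=3$. For $d=4$, these are the energy-critical Yang--Mills equations in the temporal gauge. For $d=3$, they are the Yang--Mills--Higgs equations in the Prasad--Sommerfield limit, with Higgs field $\Phi=\psi_4$. In the latter case we take $G=SU(2)$ and identify the bracket with the vector product in $\R^3$.

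A \emph{soliton} is a smooth solution $\Psi$ of the Bogomolny equations
\begin{equation}\label{bog}
b(\Psi)\equiv(F_{23}-F_{14},\ F_{31}-F_{24},\ F_{12}-F_{34})=0
\end{equation}
with $F\in L^2(\R^d)$ and, if $d=3$, with $|\Phi|\to1$ at infinity. It is called an \emph{instanton} if $d=4$ and a \emph{monopole} if $d=3$. We fix a soliton $\Psi_0$, written in the radial gauge, and prescribe initial data
\begin{equation}\label{data}
\psi_\ep(0)=\Psi_0+\ep a_{0,\ep},\qquad \partial_t\psi_\ep(0)=\ep v_{0,\ep}
\end{equation}
that satisfy the second equation in \eqref{ym}. The data are \emph{ill-prepared}: we suppose that $a_{0,\ep},v_{0,\ep}\in H^\infty(\R^d)$, but the only uniform hypothesis is
\begin{equation}\label{ill}
\|\nabla^{\Psi_0}a_{0,\ep}\|_{L^2}+\|v_{0,\ep}\|_{L^2}\le M .
\end{equation}
Thus the waves contained in the data may carry more energy than the motion of the soliton. They need not be localized or symmetric, and their frequency is not restricted.

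By the Bianchi identity, the first equation in \eqref{ym} reads $\partial_t^2\psi=-b'(\psi)^*b(\psi)$. It describes motion in the potential $\frac12\|b(\psi)\|^2_{L^2}$, which vanishes on solitons. Let a dot denote the derivative in the slow time $\tau=\ep t$, and introduce the space of \emph{zero modes}
\[
N_\Psi=\{n\in L^2:\ b'(\Psi)n=0,\ \nabla^\Psi_\mu n_\mu=0\}.
\]
If $\psi_\ep(\tau/\ep)$ tends to a limit $\Psi(\tau)$, one formally obtains
\begin{equation}\label{geo}
b(\Psi)=0,\qquad \dot\Psi\in N_\Psi,\qquad \ddot\Psi\perp N_\Psi .
\end{equation}
The space $N_\Psi$ is the tangent space to the framed moduli space of solitons, and \eqref{geo} is the equation of geodesics for its $L^2$ metric, lifted horizontally. This is the approximation proposed by Manton \cite{Man}. For ill-prepared data the formal argument is not reliable, since $\dot\psi_\ep$ contains oscillations of order one, whose products may exert a force on the soliton.

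We prove that \eqref{geo} is nevertheless the correct limit for instantons, with no further condition on the data, and for monopoles, provided that no bound state is excited. Section~\ref{s2} collects the linear theory and states the results. In Section~\ref{s3} we choose a gauge in which the solution stays within $O(\ep)$ of a moving soliton. Section~\ref{s4} shows that the fast waves leave the soliton. The limit is identified in Section~\ref{s5}.

\section{Preliminaries}\label{s2}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, and $\|\cdot\|$, $(\cdot,\cdot)$ for the norm and scalar product of $L^2$. We set $\jx=(1+|x|^2)^{1/2}$ and $q=2d/(d-2)$. A gauge transformation $g$ acts by $g\cdot\psi=g\psi g^{-1}-(\partial g)g^{-1}$.

\subsection{Solitons and zero modes}

An instanton extends to $S^4$ by Uhlenbeck's theorem \cite{Uh}. Hence, outside a ball, it admits a gauge in which
\begin{equation}\label{sing}
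|\partial^k\Psi|\le C_k|x|^{-3-k},\qquad k\ge0 .
\end{equation}
For a monopole, $1-|\Phi|=O(|x|^{-1})$, $F=O(|x|^{-2})$, and $[\Phi,F]$ decays exponentially \cite[Theorems IV.10.3, IV.10.5]{JT}. By elliptic estimates and interpolation, $\nabla(\Phi/|\Phi|)$ and $\Delta|\Phi|$ then decay exponentially with all their derivatives. In both cases, therefore,
\begin{equation}\label{sym}
|\nabla^kF|\le C_k\jx^{-2-k},\qquad k\ge0 .
\end{equation}
In the radial gauge, $\Psi_j(x)=\int_0^1s\,x_lF_{lj}(sx)\,\dd s$ for $j\le d$, so that $\Psi_0$ and all its derivatives are bounded.

Let $\cH$ be the completion of $C_c^\infty$ in the norm $\|u\|_\cH=\|\nabla^{\Psi_0}u\|$, where all four components of $\nabla$ are included. The inequalities of Kato, Sobolev and Hardy give $\|u\|_q+\|\jx^{-1}u\|\le C\|u\|_\cH$. We also have (cf.\ Taubes \cite{Ta})
\begin{equation}\label{br}
\|[a,u]\|\le C\|a\|_\cH\|u\|_\cH,\qquad \|[a,u]\|_{\cH^*}\le C\|a\|_\cH\|u\| .
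\end{equation}
The second bound is dual to the first, and the first is clear if $d=4$. If $d=3$, it follows from $|\Phi|\,|[a,u]|\le|[\Phi,a]|\,|u|+|a|\,|[\Phi,u]|$, because $[\Phi,a]\in L^2\cap L^6$ and $|\Phi|\ge1/2$ outside a ball. By density and Rellich's theorem, $[a,\cdot\,]:\cH\to L^2$ is \emph{compact} for each $a\in\cH$. In particular, $\|\nabla^\psi u\|$ is an equivalent norm on $\cH$ for each $\psi\in\Psi_0+\cH$.

We shall use the operators
\[
\cD_\psi u=\big(b'(\psi)u,\ \nabla_\mu u_\mu\big),\qquad
\cB_\psi(v,w)=(-\cD_\psi^*w,\ \cD_\psi v),\qquad H_\psi=-\nabla_\mu\nabla_\mu .
\]
Here $\cD_\psi=e_\mu\nabla_\mu$, where $e_4=1$ and $e_1,e_2,e_3$ are real antisymmetric $4\times4$ matrices obeying the quaternion relations. Thus $\cD_{\psi+a}=\cD_\psi+\beta(a)$, with $\beta(a)=e_\mu[a_\mu,\cdot\,]$. For bounded $\psi$, the operator $\cB_\psi$ is skew-adjoint in $L^2$ with domain $H^1$.

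Let $\cS=\{\Psi\in\Psi_0+H^4:\ b(\Psi)=0\}$. By elliptic regularity, each element of $\cS$ is gauge equivalent to a soliton. For $\Psi\in\cS$, a direct computation gives
\begin{equation}\label{W}
\cD_\Psi\cD_\Psi^*=H_\Psi,\qquad \cD_\Psi^*\cD_\Psi=H_\Psi+2\sum_{j\le3}e_j[F_{j4},\cdot\,].
\end{equation}

\begin{Lemma}\label{lin}
{\rm(i)} For $\Psi\in\cS$, the operator $\cD_\Psi:\cH\to L^2$ is onto. Its kernel is $N_\Psi$, which has finite dimension, and $\ker\cB_\Psi=N_\Psi\times\{0\}$.

{\rm(ii)} Let $\Pi_\Psi$ and $P_\Psi$ be the orthogonal projections onto $N_\Psi$ in $L^2$ and in $L^2(\jx^{-2}\dd x)$, respectively. In a neighbourhood of $\cS$ in $\Psi_0+H^4$, the operators $\Pi_\Psi:L^2\to H^4$ and $P_\Psi:L^2+\cH\to H^4$ have finite rank and depend smoothly on $\Psi$. The right inverse $R_\Psi:L^2\to\cH$ of $\cD_\Psi$ with $P_\Psi R_\Psi=0$ depends continuously on $\Psi\in\cS$.
\end{Lemma}

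\begin{proof}
(i) By \eqref{br}, and by approximation of $F$ in $L^2$, the last term in \eqref{W} defines a compact form on $\cH$. So $\cD_\Psi:\cH\to L^2$ has closed range and finite-dimensional kernel. If $u\in L^2$ and $\cD_\Psi^*u=0$, then $u\in H^1$, and \eqref{W} gives $\nabla u=0$, that is, $u=0$. This proves surjectivity and the formula for $\ker\cB_\Psi$.

Clearly $N_\Psi\subset H^1\subset\cH$. Conversely, let $n\in\cH$ and $\cD_\Psi n=0$. Recall that the inverse of $e_\mu\partial_\mu$ maps $L^p$ to $L^{dp/(d-p)}$ for $1<p<d$. If $d=4$, cut $n$ off to the region where the gauge \eqref{sing} is defined. Then $e_\mu\partial_\mu n\in L^{4/3}$, whence $n\in L^2$. If $d=3$, the function $f=\Phi\cdot n$ satisfies
\[
|e_\mu\partial_\mu f|\le C|F|\,|n|,\qquad |\Phi|^2|n|^2=|f|^2+|[\Phi,n]|^2 .
\]
Starting from $n\in L^6$, we obtain successively $|F||n|\in L^{3/2}$, $n\in L^3$, $|F||n|\in L^{6/5}$, and $n\in L^2$.

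(ii) The operator $\cD_\Psi\cD_\Psi^*:\cH\to\cH^*$ is invertible on $\cS$, hence near $\cS$. Therefore $\Pi_\Psi=1-\cD_\Psi^*(\cD_\Psi\cD_\Psi^*)^{-1}\cD_\Psi$ is smooth as an operator in $L^2$, and its rank is locally constant. Smoothness with values in $H^4$ follows from $(\Pi_\Psi u,0)=(1+\cB_\Psi)^{-4}(\Pi_\Psi u,0)$. With $\rho=\jx^{-2}$, we have $P=(\Pi\rho\Pi+1-\Pi)^{-1}\Pi\rho$. Finally, $(\cD_\Psi,P_\Psi):\cH\to L^2\times N_\Psi$ is a continuous family of isomorphisms by (i).
\end{proof}

\subsection{Geodesics}

By Lemma~\ref{lin}, the system
\begin{equation}\label{ode}
\dot\Psi=\Pi_\Psi p,\qquad \dot p=\dd\Pi_\Psi[\Pi_\Psi p]\,p
\end{equation}
is a smooth ordinary differential equation in $(\Psi_0+H^4)\times L^2$. It preserves the conditions $\Psi\in\cS$, $p\in N_\Psi$. Under these conditions it is equivalent to \eqref{geo}, because $\Pi\,\dd\Pi\,\Pi=0$. Thus each $p_0\in N_{\Psi_0}$ determines a unique maximal geodesic $\oPsi:[0,T^*)\to\cS$ issuing from $\Psi_0$. Both $\|p\|$ and $\|F\|$ are constant along it.

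If $T^*<\infty$, then $\|F\|_\infty$ is unbounded, so that the geodesic leaves every compact subset of the moduli space. Otherwise, elliptic estimates for $F$ and $p$ would bound all covariant derivatives of $p$ in $L^2\cap L^\infty$. As $\nabla^{\Psi_0}=\nabla^{\oPsi}-[\int_0^\tau p,\cdot\,]$, induction would bound $p$ in $H^4$, and the solution of \eqref{ode} could be continued. If $d=3$, Moser iteration for $-\Delta|F|\le C|F|^2$ bounds $\|F\|_\infty$ in terms of $\|F\|$. Hence $T^*=\infty$ for monopoles, in agreement with \cite{AH}.

\subsection{Smooth solutions}

In the variables $v=\ep^{-1}\partial_t\psi$, $w=\ep^{-1}(b(\psi),0)$ and $z=(v,w)$, system \eqref{ym} becomes
\begin{equation}\label{first}
\partial_t\psi=\ep v,\qquad \partial_tz=\cB_\psi z .
\end{equation}
In particular, $\|z\|$ is conserved. Conversely, \eqref{first} propagates the relation between $w$ and $\psi$, since $w_4$ solves a homogeneous wave equation with zero data. Now \eqref{first} is a semilinear symmetric hyperbolic system. So problem \eqref{ym}, \eqref{data} has a unique maximal smooth solution $\psi_\ep:[0,t_\ep)\to\Psi_0+H^\infty$, which can be continued as long as $(\psi,z)$ stays bounded. By finite speed of propagation and the theory of small data, it stays bounded outside a large ball on any finite time interval. Only a local singularity can therefore end its existence, and we may use the following known results.

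\begin{itemize}
\item If $d=4$, there is $\eta_*>0$, depending only on $G$ and on a bound for the total energy, such that $t_\ep<\infty$ implies
\begin{equation}\label{conc}
\sup_{t<t_\ep,\ x\in\R^4}\int_{B_r(x)}\big(|\partial_t\psi_\ep|^2+|F(\psi_\ep)|^2\big)\ge\eta_*\quad\text{for every }r>0 .
\end{equation}
This is a consequence of the local well-posedness theorem of Oh and Tataru \cite{OT}.
\item If $d=3$, then $t_\ep=\infty$; see Eardley and Moncrief \cite{EM}, and Burzlaff and O'Murchadha \cite{BO} for data with monopole asymptotics.
\end{itemize}

\subsection{Main results}

In both theorems, $\oPsi:[0,T^*)\to\cS$ is the maximal geodesic that starts from $\Psi_0$ with velocity $p_0=\Pi_{\Psi_0}v_0$.

\begin{Theorem}\label{T1}
Let $d=4$, let $G$ be any compact Lie group, and let $\Psi_0$ be any instanton. Suppose that \eqref{ill} holds and that $v_{0,\ep}\to v_0$ weakly in $L^2$.

Then $\liminf_{\ep\to0}\ep t_\ep\ge T^*$ and, for every $T<T^*$,
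\begin{equation}\label{c1}
\sup_{0\le t\le T/\ep}\big\|F(\psi_\ep(t))-F(\oPsi(\ep t))\big\|\to0 .
\end{equation}
Moreover, there are gauge transformations $g_\ep(t)$, with $\|g_\ep(t)-1\|_q\le C\ep$, such that
\begin{equation}\label{c2}
\sup_{0\le t\le T/\ep}\big\|g_\ep(t)\cdot\psi_\ep(t)-\oPsi(\ep t)\big\|_\cH\to0 .
\end{equation}
\end{Theorem}

Every family satisfying \eqref{ill} has a subsequence to which Theorem~\ref{T1} applies. Monopoles differ from instantons in that $\cB_\Psi$ may have non-zero eigenvalues, embedded in its continuous spectrum; see \cite{RS} for charge one.

\begin{Theorem}\label{T2}
Let $d=3$, and let $\Psi_0$ be an $SU(2)$ monopole of any charge. Suppose that \eqref{ill} holds and that $(a_{0,\ep},v_{0,\ep})\to(a_0,v_0)$ in $\cH\times L^2$. Write
\begin{equation}\label{dec}
z_0\equiv\big(v_0,(b'(\Psi_0)a_0,0)\big)=(p_0,0)+z_b+z_c ,
\end{equation}
where $z_b$ lies in the closed span of the eigenvectors of $\cB_{\Psi_0}$ with non-zero eigenvalue, and $z_c$ lies in the continuous spectral subspace.

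Then, for every $T<\infty$, there is $C=C(\Psi_0,p_0,T,M)$ such that
\begin{equation}\label{c3}
\limsup_{\ep\to0}\sup_{0\le t\le T/\ep}\big\|F(\psi_\ep(t))-F(\oPsi(\ep t))\big\|\le C\|z_b\|^2 .
\end{equation}
If $z_b=0$, then \eqref{c1} and \eqref{c2} hold, whatever the size of $z_c$.
\end{Theorem}

We do not obtain a rate of convergence. When $z_b\neq0$, we bound the force exerted by the bound states, but we do not identify it.

\subsection{Related results}

The geodesic approximation goes back to Manton \cite{Man}, and its consequences for monopoles were developed by Atiyah and Hitchin \cite{AH}. It was justified by Stuart for vortices \cite{St1} and for monopoles \cite{St2}; see also Speight \cite{Sp} for wave maps on a torus, and Geevechi and Jerrard \cite{GJ} for vortex filaments. The closest earlier work is \cite{St2}, from which we take the idea of a modulated soliton combined with a background gauge condition. There the data are tangent to the moduli space up to corrections of higher order in $\ep$, measured in norms stronger than the energy, and error estimates are obtained. In the notation of \eqref{dec}, this is the case $z_b=z_c=0$.

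For instantons, the approximation is widely used in physics \cite{DHKM,AS} and has been tested numerically \cite{LS}. We know of no earlier proof for general instantons, even for well-prepared data. The precise descriptions of collapse in \cite{KST,RR} concern equivariant fields of charge one. They show that $t_\ep$ may be finite, and \cite{RR} makes essential use of the Bogomolny factorization that underlies \eqref{first}.

For finite-dimensional systems with a strong constraining potential, ill-prepared data generally produce an additional force; see Rubin and Ungar \cite{RU} and Bornemann \cite{Bo}. Such a force is observed numerically for excited vortices \cite{KRW,ABW}. To exclude it, we use techniques from singular limits in fluid mechanics. Feireisl, Gallagher and Novotn\'y \cite{FGN} eliminate fast waves by means of the RAGE theorem, for an operator with constant coefficients. Local decay for an operator that depends on the solution was obtained, by another method, by M\'etivier and Schochet \cite{MS}. Testing the solution against a dispersing linear wave, as we do for monopoles, is a device used by Masmoudi \cite{Mas}.

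\section{Uniform bounds}\label{s3}

Fix $T<T^*$, and let $\cU$ be the closed $\delta$-neighbourhood of the compact set $\oPsi([0,T])$ in $\Psi_0+H^4$. We take $\delta$ so small that, on the $2\delta$-neighbourhood, $\Pi$, $P$ and their differentials are bounded and Lipschitz, $R$ is bounded, and the norms $\|\nabla^\Psi\cdot\|$ are uniformly equivalent. Unless stated otherwise, constants depend only on $\Psi_0$, $p_0$, $T$ and $M$.

After decreasing $\delta$, we also have
\begin{equation}\label{wz}
\|\jx n\|_q\le C\|n\|\qquad\text{for }\Psi\in\cS\cap\cU,\ n\in N_\Psi .
\end{equation}
To see this, let $\omega=\min\{(|x|-r)_+,L\}$. Then $\|\cD_\Psi(\omega n)\|\le\|n\|$, so that \eqref{br} and \eqref{W} give
\[
\|\omega n\|_\cH^2\le C\|n\|^2+C\|F(\Psi)\|_{L^2(|x|>r)}\|\omega n\|_\cH^2 .
\]
The last term is absorbed if $\delta$ is small and $r$ is large. We then let $L\to\infty$.

The projection $\Pi_\Psi$ need not extend to $\cH$, because zero modes decay slowly. We therefore move the soliton with the localized projection $P_\Psi$.

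\begin{Proposition}\label{mod}
For small $\ep$, there are $T_\ep\in(0,T]$ with $T_\ep<\ep t_\ep$, a curve $\Psi_\ep:[0,T_\ep]\to\cS\cap\cU$ starting at $\Psi_0$, and gauge transformations $g_\ep(\tau)$ with $g_\ep(0)=1$, such that the following holds. Either $T_\ep=T$, or $\Psi_\ep(T_\ep)\in\partial\cU$. Write $g_\ep\cdot\psi_\ep=\Psi_\ep+\ep a_\ep$, and let $z_\ep=(v_\ep,w_\ep)$ be the conjugate by $g_\ep$ of the variable $z$ in \eqref{first}. Then
\begin{gather}
\dot\Psi_\ep=P_{\Psi_\ep}v_\ep,\qquad \dot g_\ep=-\ep\alpha_\ep g_\ep,\label{m1}\\
\ep\dot z_\ep=\cB_{\Psi_\ep+\ep a_\ep}z_\ep-\ep^2[\alpha_\ep,z_\ep],\label{m2}\\
a_\ep=R_{\Psi_\ep}\Big(w_\ep+\sigma_\ep-\frac\ep2\beta(a_\ep)a_\ep\Big)+P_{\Psi_\ep}a_\ep,\label{m3}
\end{gather}
where $\alpha_\ep$ is $\mathfrak g$-valued, $\sigma_\ep$ does not depend on $\tau$, and
\begin{equation}\label{m4}
\|z_\ep\|+\|\sigma_\ep\|+\|a_\ep\|_\cH+\|\alpha_\ep\|_\cH+\|\dot\Psi_\ep\|_{H^4}+\|\partial_\tau(P_{\Psi_\ep}a_\ep)\|_{H^4}\le C .
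\end{equation}
\end{Proposition}

\begin{proof}
We drop the index $\ep$ and write $\psi=g\cdot\psi_\ep=\Psi+\ep a$.

\emph{Step 1: construction.} We regard \eqref{m1} as an equation for $(\Psi,g)$, in which $\alpha\in\cH$ is defined by
\begin{equation}\label{al}
-\nabla^\Psi_\mu\nabla^\psi_\mu\alpha=[v_\mu+(P_\Psi v)_\mu,\ a_\mu].
\end{equation}
Suppose that $\Psi\in\cU$ and $\ep\|a\|_\cH\le\eta$, where $\eta$ is a small constant. By \eqref{br} and the Lax--Milgram lemma, \eqref{al} has a unique solution, and
\begin{equation}\label{al2}
\|\alpha\|_\cH\le C\|v\|\,\|a\|_\cH .
\end{equation}

Let $X$ be the space of matrix-valued $\gamma\in\cH$ with $\nabla^{\Psi_0}\gamma\in H^2$. It is a Banach algebra, contained in $L^\infty$, and it acts on $H^2$ by multiplication. For $G$-valued $g\in1+X$, we have
\[
\psi-\Psi_0=g(\psi_\ep-\Psi_0)g^*-(\nabla^{\Psi_0}g)g^*,
\]
so that $a$ and $v$ are smooth functions of $(\tau,\Psi,g)$ with values in $H^2$. Coefficients in $H^2$ are subcritical for $d\le4$. Hence, by elliptic regularity, the operator in \eqref{al} is an isomorphism from $X$ onto $\cH^*\cap H^1$, and its inverse is bounded in terms of $\|\ep a\|_{H^2}$. Thus \eqref{m1} is a locally Lipschitz equation in $(\Psi_0+H^4)\times(1+X)$. It preserves the condition $b(\Psi)=0$, and $g$ remains $G$-valued.

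Let $[0,T_\ep)$ be the largest subinterval of $[0,\min\{T,\ep t_\ep\})$ on which the solution exists, $\Psi$ is interior to $\cU$, and $\ep\|a\|_\cH<\eta$.

\emph{Step 2: bounds independent of $\ep$.} Transforming \eqref{first} by $g$, we obtain \eqref{m2} and
\begin{equation}\label{adot}
\ep\dot a=(1-P_\Psi)v+\ep\nabla^\psi\alpha .
\end{equation}
The norm $\|z\|$ is constant, and it is bounded by \eqref{ill} and \eqref{br}. The constraint $\nabla^\psi_\mu v_\mu=0$ gives $\nabla^\Psi_\mu v_\mu=\ep[v_\mu,a_\mu]$, while $\nabla_\mu^\Psi(P_\Psi v)_\mu=0$. Therefore
\[
\partial_\tau(\nabla^\Psi_\mu a_\mu)=[(P_\Psi v)_\mu,a_\mu]+[v_\mu,a_\mu]+\nabla^\Psi_\mu\nabla^\psi_\mu\alpha=0 .
\]
So $\sigma=(0,0,0,\nabla^\Psi_\mu a_\mu)$ is constant in time and bounded in $L^2$. Expanding $b(\Psi+\ep a)$, we find $\cD_\Psi a=w+\sigma-\frac\ep2\beta(a)a$, which gives \eqref{m3}. For small $\eta$, it follows that
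\[
\|a\|_\cH\le C\big(1+\|P_\Psi a\|_{H^4}\big).
\]
On the other hand, $P_\Psi$ annihilates the singular term in \eqref{adot}. By \eqref{al2},
\[
\|\partial_\tau(P_\Psi a)\|_{H^4}=\big\|\dd P_\Psi[\dot\Psi]a+P_\Psi\nabla^\psi\alpha\big\|_{H^4}\le C\|a\|_\cH .
\]
Gronwall's lemma now yields \eqref{m4} on $[0,T_\ep)$.

\emph{Step 3: continuation.} By \eqref{m4}, $\|F(\psi)-F(\Psi)\|+\|\partial_t\psi_\ep\|\le C\ep$, and $F(\Psi)$ is bounded in $L^\infty$. For small $\ep$, this excludes \eqref{conc} up to time $T_\ep/\ep$. Hence $T_\ep<\ep t_\ep$.

In the rest of the proof, bounds may depend on $\ep$. The gauge-invariant functions $|z|$ and $|\nabla^\psi z|$ are bounded in $L^2\cap L^\infty$ on $[0,T_\ep)$. By \eqref{adot}, $a$ is bounded in $L^2$, hence in $H^1$. Consequently $z$ is bounded in $H^1\cap W^{1,q}$. The equation for $\cD_\Psi a$ gives
\[
\|a\|_{H^2}\le C\big(\|w\|_{H^1}+\|\sigma\|_{H^1}+\|a\|+\ep\|a\|_\cH\|a\|_{H^2}\big),
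\]
with $C$ independent of $\ep$, so that $a$ is bounded in $H^2$. Then $\alpha$ is bounded in $X$, and $(\Psi,g)$ has a limit at $T_\ep$. Since $\ep\|a\|_\cH\le C\ep<\eta$, maximality leaves only the two stated alternatives.
\end{proof}

By \eqref{m1} and \eqref{m4}, $\|g_\ep-1\|_q\le C\ep$. As $F(\Psi_\ep)$ is bounded in $L^d$, we deduce that
\begin{equation}\label{close}
\|g_\ep\cdot\psi_\ep-\Psi_\ep\|_\cH+\|F(\psi_\ep)-F(\Psi_\ep)\|\le C\ep\qquad\text{for }\tau\le T_\ep .
\end{equation}

Extend $\Psi_\ep$ to $[0,T]$ by a constant. These curves are equi-Lipschitz, and their values lie in a precompact set. Indeed, given a small step $h$, define
\[
\Xi_0=\Psi_0,\qquad \Xi_{j+1}=\Xi_j+\Pi_{\Xi_j}\big(\Psi_\ep(jh+h)-\Psi_\ep(jh)\big).
\]
Since $\dot\Psi_\ep=\Pi_{\Psi_\ep}\dot\Psi_\ep$, the errors $\epsilon_j=\|\Xi_j-\Psi_\ep(jh)\|_{H^4}$ satisfy $\epsilon_{j+1}\le\epsilon_j+Ch(\epsilon_j+h)$, whence $\epsilon_j\le Ch$. As $\Pi$ is continuous and of finite rank, each $\Xi_j$ lies in a compact set independent of $\ep$.

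Next, let $p_\ep=\Pi_{\Psi_\ep}v_\ep$. Since $\Pi_\Psi\cD_\Psi^*=0$, equation \eqref{m2} gives
\begin{equation}\label{slow}
\dot p_\ep=\dd\Pi_{\Psi_\ep}[P_{\Psi_\ep}v_\ep]\,v_\ep-\Pi_{\Psi_\ep}\big(\beta(a_\ep)^*w_\ep+\ep[\alpha_\ep,v_\ep]\big).
\end{equation}
By duality, $\Pi$ maps $\cH^*$ to $L^2$. So the right-hand side is bounded in $L^2$, by \eqref{br}. The values of $p_\ep$ also lie in a compact set. Passing to a subsequence, we may thus assume that $T_\ep\to T_0$, where $T_0>0$ by \eqref{m4}, and that
\begin{equation}\label{lim}
\Psi_\ep\to\Psi\ \text{ in }C([0,T];\Psi_0+H^4),\qquad p_\ep\to p\ \text{ in }C(I;L^2)
\end{equation}
for every interval $I=[0,T_1]$ with $T_1<T_0$. The limits are Lipschitz, $p\in N_\Psi$, and $(\Psi,p)(0)=(\Psi_0,p_0)$. We fix such an interval $I$.

\section{Propagation of fast waves}\label{s4}

We call a bounded family $\zeta_\ep$ in $L^\infty(I;L^2)$ \emph{evanescent} if
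\[
\int_I|(\zeta_\ep(\tau),\varphi)|^2\,\dd\tau\to0\qquad\text{for every }\varphi\in L^2 .
\]
In that case $K_\tau\zeta_\ep\to0$ strongly in $L^2(I;Y)$, for any norm-continuous family of compact operators $K_\tau$ from $L^2$ to a Hilbert space $Y$. This follows by approximating $K_\tau$ with piecewise constant operators of finite rank.

\subsection{Point spectrum for instantons}

\begin{Lemma}\label{noeig}
If $d=4$ and $\Psi\in\cS$, then $\cB_\Psi$ has no non-zero eigenvalue.
\end{Lemma}

\begin{proof}
By \eqref{W}, it suffices to show that $H_\Psi u=\lambda u$, with $u\in H^2$ real and $\lambda>0$, implies $u=0$. This is a version for systems of Kato's theorem \cite{Ka}, and we give the usual multiplier argument. In the gauge \eqref{sing}, with $r=|x|$,
\begin{equation}\label{helm}
|\Delta u+\lambda u|\le Cr^{-3}(|u|+|\partial u|).
\end{equation}
Let $\chi$ be a cut-off function that vanishes for $r\le r_0$ and equals $1$ for $r\ge r_0+1$. Given $\kappa,L\ge1$, use a logarithmic cut-off to find $k\in C_c^\infty[0,\infty)$ with
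\[
0\le k\le\kappa,\qquad k=\kappa\ \text{ on }[0,L],\qquad |rk'|\le\frac{\lambda}{8\kappa},\qquad|(rk')'|\le\frac\lambda4 .
\]
The function $\phi=\int_0^rk$ is bounded. Set $f=r^{3/2}e^\phi\chi u$ and $\Lambda=-\Delta_{S^3}+3/4$. Then
\[
h\equiv r^{3/2}e^\phi(\Delta+\lambda)(\chi u)=f''-2kf'+(\lambda+k^2-k')f-r^{-2}\Lambda f .
\]
Multiply by $-2rf'$ and integrate over $(0,\infty)\times S^3$. The boundary terms vanish along a sequence of radii, since $u,\partial u\in L^2$. We get
\[
-2\int rh\cdot f'=\int\Big((1+4rk)|f'|^2+\big(r(\lambda+k^2-k')\big)'|f|^2+r^{-2}\Lambda f\cdot f\Big).
\]
The coefficient of $|f|^2$ is at least $k^2+\lambda/2$. By the Cauchy--Schwarz inequality,
\[
\int e^{2\phi}\big(|\chi u|^2+|\partial(\chi u)|^2\big)\dd x\le C(\lambda)\int r^2e^{2\phi}|(\Delta+\lambda)(\chi u)|^2\dd x .
\]
Fix $r_0$ so large that the contribution of \eqref{helm} is absorbed on the left. The remaining terms are supported in $r\le r_0+1$. Letting $L\to\infty$, we find $\int e^{2\kappa r}|\chi u|^2\le Ce^{2\kappa(r_0+1)}$, with $C$ independent of $\kappa$. Thus $u=0$ for $r>r_0+1$. Unique continuation for elliptic systems with principal part $\Delta$ (Aronszajn \cite{Ar}) gives $u=0$ everywhere.
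\end{proof}

\subsection{RAGE theorem}

The next statement is \cite[Theorem 5.8]{CFKS}.

\begin{Theorem}
Let $\cB$ be a skew-adjoint operator in a Hilbert space, let $Q^c$ be the projection onto the orthogonal complement of its eigenvectors, and let $K$ be compact. Then $S^{-1}\int_0^Se^{-s\cB}KQ^ce^{s\cB}\,\dd s\to0$ in operator norm as $S\to\infty$.
\end{Theorem}

As in \cite{FGN}, we use it as an estimate that is uniform in the data. Taking $K=(\cdot,\varphi)\varphi$, we obtain
\begin{equation}\label{rage}
\sup_{\|u\|\le1}\frac1S\int_0^S|(e^{s\cB}Q^cu,\varphi)|^2\,\dd s\to0\qquad\text{as }S\to\infty .
\end{equation}

\subsection{Application to instantons}

The operator in \eqref{m2} changes by an amount of order one during the evolution. We therefore freeze it on windows of length $\ep S$. The uniformity in \eqref{rage} means that nothing need be known about the solution at the start of a window.

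\begin{Proposition}\label{Pinst}
If $d=4$, the family $z_\ep-(p_\ep,0)$ is evanescent.
\end{Proposition}

\begin{proof}
Let $\cB_\tau=\cB_{\Psi(\tau)}$. By Lemmas~\ref{lin} and~\ref{noeig}, the projection onto its continuous subspace is $Q^c_\tau(v,w)=(v-\Pi_{\Psi(\tau)}v,w)$. Fix $\tau\in I$, $S>0$ and $\theta\in H^1$. For $0\le s\le S$, relations \eqref{br}, \eqref{m2} and \eqref{m4} give
\[
\Big|\frac{\dd}{\dd s}\big(z_\ep(\tau+\ep s),e^{s\cB_\tau}\theta\big)\Big|\le C\big(\|\Psi_\ep(\tau+\ep s)-\Psi(\tau)\|_\cH+\ep\big)\|\theta\|_{H^1}.
\]
The right-hand side tends to zero uniformly in $s$. Hence, for each $s$,
\[
z_\ep(\tau+\ep s)-e^{s\cB_\tau}z_\ep(\tau)\to0\quad\text{weakly in }L^2 .
\]
Let $f_\ep=|(z_\ep-(p_\ep,0),\varphi)|^2$. Since $\Pi_{\Psi_\ep(\tau+\ep s)}\to\Pi_{\Psi(\tau)}$ in norm, it follows that
\[
\limsup_{\ep\to0}\frac1S\int_0^Sf_\ep(\tau+\ep s)\,\dd s\le C\delta_S(\tau),
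\]
where $\delta_S(\tau)$ is the left-hand side of \eqref{rage} for $\cB_\tau$. The functions $f_\ep$ are uniformly bounded, so that
\[
\int_If_\ep\,\dd\tau=\int_I\frac1S\int_0^Sf_\ep(\tau+\ep s)\,\dd s\,\dd\tau+O(\ep S).
\]
By Fatou's lemma, $\limsup_\ep\int_If_\ep\le C\int_I\delta_S$. The last integral tends to zero as $S\to\infty$, by \eqref{rage} and dominated convergence.
\end{proof}

\subsection{Escape of radiation from monopoles}

Let $d=3$. The previous argument does not apply, since the moving monopole may have eigenvalues and could in principle capture radiation. We show instead that the initial radiation leaves and does not return. In this subsection, $H$, $\cD$, $\cB$, $\nabla$ and $\Phi$ refer to $\Psi_0$, and constants may depend on the linear wave under consideration.

We need the minimal velocity estimate of Hunziker, Sigal and Soffer \cite[Theorem 1.1]{HSS}. Let $H$ and $A$ be self-adjoint, and suppose that all iterated commutators of $\chi(H)$ with $A$ are bounded for $\chi\in C_c^\infty(\R)$. Suppose also that Mourre's inequality
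\begin{equation}\label{mourre}
1_J(H)\,i[H,A]\,1_J(H)\ge\theta\,1_J(H),\qquad\theta>0,
\end{equation}
holds on an open interval $J$. Then, for $\chi\in C_c^\infty(J)$, $\ell\in\R$, $s\geq1$ and every $m$,
\begin{equation}\label{hss}
\big\|1_{(-\infty,\ell+\theta s/2)}(A)\,e^{-isH}\chi(H)\,1_{(\ell,\infty)}(A)\big\|\le C_ms^{-m}.
\end{equation}

\begin{Lemma}\label{decay}
For all $u$ in a set whose span is dense in the continuous subspace of $\cB$, the wave $\zeta(t)=e^{t\cB}u$ satisfies
\begin{equation}\label{d1}
\|\jx^{-2}\zeta(t)\|\le Ct^{-2},\qquad \lim_{S\to\infty}\frac1S\int_0^S\|\zeta(t)\|_6\,\dd t=0 .
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1: Mourre's inequality.} Write $H=-\sum_{j\le3}\nabla_j^2+V$, where the matrix $V=-(\ad\Phi)^2$ has eigenvalues $0$ and $|\Phi|^2$. Let $A=-i(x\cdot\partial+3/2)$. In the radial gauge, $x\cdot\partial=x\cdot\nabla$. Moreover, $[\nabla_j,x\cdot\nabla]=\nabla_j+x_l\ad F_{jl}$. By \eqref{sym},
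\[
i[H,A]=-2\sum_{j\le3}\nabla_j^2+W,
\]
where $W$ is of first order, with coefficients $O(\jx^{-1})$. For the same reason, all iterated commutators of $H$ with $A$ map $H^2$ to $L^2$. The Helffer--Sj\"ostrand formula shows that those of $\chi(H)$ map $L^2$ to $H^2$. In particular, $\jx^{-2}\chi(H)(1+A^2)$ is bounded.

We claim that \eqref{mourre} holds near each $\lambda\in(0,\infty)\setminus\{1\}$ that is not an eigenvalue. Otherwise, there are unit vectors $u_n$ with $(H-\lambda)u_n\to0$ and $\limsup(i[H,A]u_n,u_n)\le0$. They tend to zero weakly in $H^2$, hence strongly in $H^1_{\rm loc}$. Therefore $Wu_n\to0$, and so $\nabla_ju_n\to0$ in $L^2$ for $j\le3$. Pairing $(H-\lambda)u_n$ with $(V-\lambda)u_n$ gives $(V-\lambda)u_n\to0$. But $V-\lambda$ is uniformly invertible for large $|x|$. Thus $u_n\to0$ in $L^2$, a contradiction.

Only countably many $\lambda$ have been excluded. Hence the vectors
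\[
f_0=\chi(H)1_{(\ell,\infty)}(A)\varphi,\qquad \varphi\in L^2,\ \ell\in\R,\ \chi\in C_c^\infty(J),
\]
with $J\subset(0,\infty)$ as in \eqref{mourre}, span a dense part of the continuous subspace of $H$. By \eqref{W}, the map
\[
(f_+,f_-)\mapsto2^{-1/2}\sum_\pm(-\cD^*H^{-1/2}f_\pm,\ \pm if_\pm)
\]
is unitary onto $(\ker\cB)^\perp$, and it transforms $\pm i\sqrt H$ into $\cB$. So it suffices to consider
\[
\zeta=\operatorname{Re}(-\cD^*f,\partial_tf),\qquad f(t)=e^{-it\sqrt H}f_0 .
\]
Note that $f$ is bounded in every Sobolev space, and that $\partial_tf$ and $Hf$ have the same form as $f$.

\emph{Step 2: local decay.} Take $\chi_1\in C_c^\infty(J)$ equal to $1$ on the support of $\chi$, and write
\[
\chi_1(\lambda)e^{-it\sqrt\lambda}=\int k_t(s)e^{-is\lambda}\,\dd s .
\]
The kernel $k_t$ is uniformly bounded. By non-stationary phase, it is $O((t+|s|)^{-m})$ for every $m$ outside an interval $ct\le s\le Ct$, where $c>0$. Thus \eqref{hss} gives $\|1_{(-\infty,\ell+\theta ct/2)}(A)f(t)\|\le Ct^{-2}$, and therefore $\|(1+A^2)^{-1}f(t)\|\le Ct^{-2}$. Since $f=\chi_1(H)f$, we obtain $\|\jx^{-2}f(t)\|\le Ct^{-2}$. The same holds for $\partial_tf$ and $Hf$, hence for $\nabla f$. This proves the first part of \eqref{d1}.

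\emph{Step 3: dispersion.} Fix $S\ge1$. Take a partition of unity $\chi_n$, subordinate to balls $B_n=B_S(x_n)$ with bounded overlap, such that $|\partial^k\chi_n|\le C_kS^{-k}$. On $B_n$ use the radial gauge centred at $x_n$. By \eqref{sym}, as $|x_n|\to\infty$, the coefficients of $H$ on $B_n$ approach those of $-\Delta+V_n$, where $V_n$ is the projection orthogonal to $\Phi(x_n)$. So, for all but finitely many $n$,
\[
|(\partial_t^2-\Delta+V_n)(\chi_nf)|\le CS^{-1}1_{B_n}(|f|+|\nabla f|).
\]
The wave and Klein--Gordon equations in $\R^3$ both satisfy the Strichartz estimate in $L^8_{t,x}$, for data in $H^1\times L^2$ and sources in $L^1_tL^2_x$. Apply it on $(t,t+S)$ and sum the squares over these $n$, using Minkowski's inequality for the sources. The result is bounded independently of $S$ and $t$. By Step 2 and interpolation, the finitely many remaining pieces tend to zero as $t\to\infty$. Hence
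\[
\limsup_{t\to\infty}\int_t^{t+S}\|f(s)\|_8^8\,\dd s\le C,
\]
with $C$ independent of $S$. Thus $\|f(t)\|_8\to0$ in Ces\`aro mean. Interpolating with the Sobolev bounds, we get the same for $\|f\|_{W^{1,6}}$ and $\|\partial_tf\|_6$.
\end{proof}

\begin{Proposition}\label{Pmon}
Let $d=3$. For every $u$ in the continuous subspace of $\cB$,
\[
\sup_{\tau\le T_\ep}\big|(z_\ep(\tau),e^{\tau\cB/\ep}u)-(z_\ep(0),u)\big|\to0 .
\]
\end{Proposition}

\begin{proof}
By density, we may take $u$ and $\zeta$ as in Lemma~\ref{decay}. Since $\dot\Psi_\ep\in N_{\Psi_\ep}$, estimate \eqref{wz} gives $\|\jx(\Psi_\ep(\ep t)-\Psi_0)\|_6\le C\ep t$. Both $a_\ep$ and $\alpha_\ep$ are bounded in $L^6$. Hence \eqref{m2} implies
\[
\Big|\frac{\dd}{\dd t}\big(z_\ep(\ep t),\zeta(t)\big)\Big|\le C\ep\big(t\|\jx^{-1}\zeta(t)\|_3+\|\zeta(t)\|_3\big)\le C\ep\|\zeta(t)\|_6^{1/2}.
\]
In the last step we used $\|\jx^{-1}\zeta\|_3^2\le\|\jx^{-2}\zeta\|\,\|\zeta\|_6$ and the first part of \eqref{d1}. By the second part, the integral over $0\le t\le T/\ep$ tends to zero.
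\end{proof}

\section{The limit system}\label{s5}

\subsection{Identifying the limit}

Evanescent waves do not contribute to the limit of \eqref{slow}, and any remaining oscillation contributes only quadratically.

\begin{Proposition}\label{Plim}
Suppose that $z_\ep=(p_\ep,0)+\zeta_\ep+y_\ep$, where $\zeta_\ep$ is evanescent and $\|y_\ep\|^2\to E$ in $L^1(I)$. Then, almost everywhere in $I$,
\begin{equation}\label{limit}
\dot\Psi=p,\qquad \big\|\dot p-\dd\Pi_\Psi[p]\,p\big\|\le CE .
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{m2}, every weak limit of $z_\ep$ in $L^2(I;L^2)$ takes values in $\ker\cB_\Psi=N_\Psi\times\{0\}$. It therefore equals $(p,0)$. Consequently, $y_\ep\to0$ weakly, and \eqref{m1} gives $\dot\Psi=P_\Psi p=p$.

Write $\zeta_\ep=(\zeta_\ep^1,\zeta_\ep^2)$ and $y_\ep=(y_\ep^1,y_\ep^2)$. Pair \eqref{slow} with a unit vector $\varphi\in L^2$, and integrate over an interval $I'\subset I$. Up to errors $o(1)$, we may discard the term with $\alpha_\ep$, and replace $\Psi_\ep$ and $p_\ep$ by $\Psi$ and $p$. Two terms remain.

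The first is $\Gamma_\tau(v_\ep,v_\ep)$, where $\Gamma_\tau(u,u')=(\dd\Pi_\Psi[P_\Psi u]u',\varphi)$ is a continuous family of bilinear forms of finite rank. Insert $v_\ep=p+\zeta_\ep^1+y_\ep^1+o(1)$. The terms containing $\zeta^1_\ep$ tend to zero by evanescence. The cross terms between $p$ and $y_\ep^1$ tend to zero by weak convergence. What is left is $\Gamma_\tau(p,p)+O(\|y_\ep\|^2)$.

The second is $-(w_\ep,K_\tau a_\ep)$, where $K_\tau a=\beta(a)\Pi_{\Psi(\tau)}\varphi$ defines a continuous family of compact operators from $\cH$ to $L^2$. The contribution of $\zeta_\ep^2$ to $w_\ep$ can be neglected, because $K_\tau^*\zeta_\ep^2\to0$ strongly. By \eqref{m3},
\[
K_\tau a_\ep=K_\tau R_\Psi y_\ep^2+K_\tau R_\Psi\zeta_\ep^2+K_\tau R_\Psi\sigma_\ep+K_\tau P_{\Psi_\ep}a_\ep+o(1).
\]
Along a further subsequence, $\sigma_\ep$ converges weakly, and $P_{\Psi_\ep}a_\ep$ converges uniformly by \eqref{m4} and the Arzel\`a--Ascoli theorem. So all terms on the right except the first converge strongly in $L^2(I;L^2)$. Their products with $y_\ep^2$ vanish in the limit. The first term contributes $O(\|y_\ep\|^2)$.

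Altogether, $\big|\int_{I'}(\dot p-\dd\Pi_\Psi[p]p,\varphi)\,\dd\tau\big|\le C\int_{I'}E\,\dd\tau$. Since $I'$ and $\varphi$ are arbitrary, \eqref{limit} follows.
\end{proof}

\subsection{Uniqueness and stability of the limit}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Proposition~\ref{Pinst}, we may apply Proposition~\ref{Plim} with $y_\ep=0$. Thus $(\Psi,p)$ solves \eqref{ode}, and uniqueness gives $\Psi=\oPsi$ on $[0,T_0]$. In particular, $\Psi_\ep(T_\ep)$ tends to $\oPsi(T_0)$, which is interior to $\cU$. By Proposition~\ref{mod}, $T_\ep=T<\ep t_\ep$ for small $\ep$. Now \eqref{c1} and \eqref{c2} follow from \eqref{close} and \eqref{lim}. Every sequence $\ep\to0$ has a subsequence for which this argument applies, so the conclusions hold for the whole family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Here $z_\ep(0)\to z_0$ in $L^2$. Set $\zeta_\ep(\tau)=\exp(\tau\cB_{\Psi_0}/\ep)z_c$, which is evanescent by \eqref{rage}, and let $y_\ep=z_\ep-(p_\ep,0)-\zeta_\ep$. Then
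\[
\|y_\ep\|^2=\|z_\ep(0)\|^2+\|z_c\|^2-2(z_\ep,\zeta_\ep)-\|p_\ep\|^2+2(\zeta^1_\ep,p_\ep).
\]
By Proposition~\ref{Pmon}, $(z_\ep,\zeta_\ep)\to\|z_c\|^2$ uniformly. The last term tends to zero in $L^1(I)$. As the decomposition \eqref{dec} is orthogonal, \eqref{limit} holds with
\[
E(\tau)=\|z_b\|^2+\|p_0\|^2-\|p(\tau)\|^2\ge0 .
\]
Since $\Pi\,\dd\Pi\,\Pi=0$, we have
\[
|\dot E|=2\big|(p,\ \dot p-\dd\Pi_\Psi[p]p)\big|\le CE,
\]
whence $E\le C\|z_b\|^2$. So $(\Psi,p)$ solves \eqref{ode} up to an error of this size. By Gronwall's lemma,
\[
\sup_{\tau\le T_0}\|\Psi(\tau)-\oPsi(\tau)\|_{H^4}\le C\|z_b\|^2 .
\]
If the right-hand side is smaller than $\delta$, then $T_\ep=T$ for small $\ep$, as before. In this case \eqref{close} gives \eqref{c3}, and it gives \eqref{c1} and \eqref{c2} when $z_b=0$. Otherwise $\|z_b\|^2\ge\delta/C$, and \eqref{c3} holds with a larger constant, because both curvatures are bounded in $L^2$ by conservation of energy.
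\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} J.~P. Allen and D.~J. Smith, The low energy dynamics of charge two dyonic instantons, \emph{J. High Energy Phys.} (2013), no.~2, 113.

\bibitem{ABW} A. Alonso-Izquierdo, M. Bachmaier and A. Wereszczynski, From BPS geodesics to mode-driven dynamics in the scattering of multiple BPS vortices, arXiv:2603.04495.

\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} \textbf{36} (1957), 235--249.

\bibitem{AH} M. Atiyah and N. Hitchin, \emph{The Geometry and Dynamics of Magnetic Monopoles}, Princeton University Press, 1988.

\bibitem{Bo} F. Bornemann, \emph{Homogenization in Time of Singularly Perturbed Mechanical Systems}, Lecture Notes in Math. 1687, Springer, 1998.

\bibitem{BO} J. Burzlaff and N. O'Murchadha, Global existence of time-dependent Yang--Mills--Higgs monopoles, \emph{Comm. Math. Phys.} \textbf{105} (1986), 85--98.

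\bibitem{CFKS} H.~L. Cycon, R.~G. Froese, W. Kirsch and B. Simon, \emph{Schr\"odinger Operators}, Springer, 1987.

\bibitem{DHKM} N. Dorey, T.~J. Hollowood, V.~V. Khoze and M.~P. Mattis, The calculus of many instantons, \emph{Phys. Rep.} \textbf{371} (2002), 231--459.

\bibitem{EM} D.~M. Eardley and V. Moncrief, The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space, I, II, \emph{Comm. Math. Phys.} \textbf{83} (1982), 171--191, 193--212.

\bibitem{FGN} E. Feireisl, I. Gallagher and A. Novotn\'y, A singular limit for compressible rotating fluids, \emph{SIAM J. Math. Anal.} \textbf{44} (2012), 192--205.

\bibitem{GJ} A. Geevechi and R.~L. Jerrard, Adiabatic approximation of Abelian Higgs models, arXiv:2512.12525.

\bibitem{HSS} W. Hunziker, I.~M. Sigal and A. Soffer, Minimal escape velocities, \emph{Comm. Partial Differential Equations} \textbf{24} (1999), 2279--2295.

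\bibitem{JT} A. Jaffe and C. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser, 1980.

\bibitem{Ka} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, \emph{Comm. Pure Appl. Math.} \textbf{12} (1959), 403--425.

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, Renormalization and blow up for the critical Yang--Mills problem, \emph{Adv. Math.} \textbf{221} (2009), 1445--1521.

\bibitem{KRW} S. Krusch, M. Rees and T. Winyard, Scattering of vortices with excited normal modes, \emph{Phys. Rev. D} \textbf{110} (2024), 056050.

\bibitem{LS} J.~M. Linhart and L.~A. Sadun, Fast and slow blowup in the $S^2$ sigma model and the $(4+1)$-dimensional Yang--Mills model, \emph{Nonlinearity} \textbf{15} (2002), 219--238.

\bibitem{Man} N.~S. Manton, A remark on the scattering of BPS monopoles, \emph{Phys. Lett. B} \textbf{110} (1982), 54--56.

\bibitem{Mas} N. Masmoudi, Incompressible, inviscid limit of the compressible Navier--Stokes system, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{18} (2001), 199--224.

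\bibitem{MS} G. M\'etivier and S. Schochet, The incompressible limit of the non-isentropic Euler equations, \emph{Arch. Ration. Mech. Anal.} \textbf{158} (2001), 61--90.

\bibitem{OT} S.-J. Oh and D. Tataru, The hyperbolic Yang--Mills equation for connections in an arbitrary topological class, \emph{Comm. Math. Phys.} \textbf{365} (2019), 685--739.

\bibitem{RR} P. Rapha\"el and I. Rodnianski, Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{115} (2012), 1--122.

\bibitem{RU} H. Rubin and P. Ungar, Motion under a strong constraining force, \emph{Comm. Pure Appl. Math.} \textbf{10} (1957), 65--87.

\bibitem{RS} K.~M. Russell and B.~J. Schroers, On resonances and bound states of the 't~Hooft--Polyakov monopole, \emph{Phys. Rev. D} \textbf{83} (2011), 065004.

\bibitem{Sp} J.~M. Speight, The adiabatic limit of wave map flow on a two-torus, \emph{Trans. Amer. Math. Soc.} \textbf{367} (2015), 8997--9026.

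\bibitem{St1} D. Stuart, Dynamics of Abelian Higgs vortices in the near Bogomolny regime, \emph{Comm. Math. Phys.} \textbf{159} (1994), 51--91.

\bibitem{St2} D. Stuart, The geodesic approximation for the Yang--Mills--Higgs equations, \emph{Comm. Math. Phys.} \textbf{166} (1994), 149--190.

\bibitem{Ta} C.~H. Taubes, Stability in Yang--Mills theories, \emph{Comm. Math. Phys.} \textbf{91} (1983), 235--263.

\bibitem{Uh} K.~K. Uhlenbeck, Removable singularities in Yang--Mills fields, \emph{Comm. Math. Phys.} \textbf{83} (1982), 11--29.

\end{thebibliography}

\end{document}
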